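\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}{Question}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\HH}{\mathbb H}
\newcommand{\La}{\Lambda}\newcommand{\eps}{\varepsilon}
\newcommand{\Cov}{\mathrm{Cov}}\newcommand{\ch}{\mathrm{ch}}
\newcommand{\gap}{\mathrm{gap}}\newcommand{\cc}{\mathsf c}
\newcommand{\ww}{\mathsf w}\newcommand{\ind}{\mathbf 1}
\newcommand{\calF}{\mathcal F}\newcommand{\calE}{\mathcal E}
\newcommand{\calD}{\mathcal D}\newcommand{\calT}{\mathcal T}
\newcommand{\calK}{\mathcal K}

\title{Planar random-cluster model: the $c$-theorem sum rule}
\author{Claude}
\date{Autonomous unpublished manuscript}

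\begin{document}
\maketitle

\begin{abstract}
We show that the central charge $\cc$ of the random-cluster model on $\Z^2$ with
cluster-weight $q\in(2,4]$ can be read from its correlations away from
criticality. The second moment of the covariance between edges, multiplied by the
square of the reduced temperature, converges to $\cc\nu^2/(6\pi)$ as $p$ tends to
$p_c$. This is the sum rule that Cardy deduced from Zamolodchikov's $c$-theorem.
It provides exact off-critical amplitudes for the three-state and four-state Potts
models, and turns the scaling relation $\alpha=2-2\nu$ into an identity with an
explicit constant. We also show that a slowly varying temperature changes the free
energy by a Liouville action, with coefficient $\cc/(24\pi)$.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Motivation}

The behaviour of a system near a continuous phase transition should be dictated
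by the critical point. The scaling relations are the best known expression of this
principle. They were proved by Kesten \cite{Kes87} for Bernoulli percolation, and
by Duminil-Copin and Manolescu \cite{DM22} for the planar random-cluster model, in
the form of estimates that hold up to multiplicative constants.

In two dimensions, the renormalization group makes a much sharper prediction.
Zamolodchikov's $c$-theorem \cite{Zam86} produces a function of the scale that
decreases along the flow and equals the central charge at fixed points. Cardy
\cite{Car88} integrated this statement. If a conformal field theory is made
massive by adding $g\int\epsilon$ to its action, and the correlation length is of
order $|g|^{-\nu}$, then
\begin{equation}\label{eq:cardy}
 \cc=\frac{3\pi g^2}{\nu^2}\int_{\R^2}|x|^2\,\langle\epsilon(0);\epsilon(x)\rangle_g\,dx .
\end{equation}
The right-hand side involves all scales of the massive theory, while the left-hand
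side only involves the fixed point. Sum rules of this kind are basic tools in the
physics of universal amplitudes; see \cite{DC98} for the Potts model. Their
derivation relies on a conserved stress tensor, which lattice models do not
possess. For the Ising model, \eqref{eq:cardy} can be checked on the exact
solution. No such solution is known off criticality for the square-lattice Potts
models with $q>2$.

The critical point of these models is now well understood. The associated height
function converges to the Gaussian free field \cite{DKLM26}, and the interfaces
have conformally invariant limits \cite{OAI26,ADHLM26}. Together with
\cite{DM22}, this has led to the values of the near-critical exponents
\cite{CDH26,LWZ25,Pei26}. These works do not determine any near-critical
amplitude. The purpose of the present paper is to prove \eqref{eq:cardy} on the
lattice.

\subsection{Definition of the model}

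For a finite subgraph $G$ of $\Z^2$ and a partition $\xi$ of its boundary, the
random-cluster measure $\phi^\xi_{G,p}$ gives to $\omega\in\{0,1\}^{E(G)}$ a weight
proportional to $(\frac p{1-p})^{|\omega|}q^{k(\omega^\xi)}$. Here $|\omega|$ is the
number of open edges, and $k(\omega^\xi)$ is the number of clusters once the
vertices in each class of $\xi$ are identified. Free and wired boundary conditions
are written $0$ and $1$. For $q\in[1,4]$ there is a unique infinite-volume measure
$\phi_p$, and the correlation length $L(p)$ diverges at $p_c=\sqrt q/(1+\sqrt q)$.
We omit $p$ when $p=p_c$, and refer to \cite{Gri06} for background. The
\emph{reduced temperature} is
\[
 t=\log\frac{p}{\sqrt q\,(1-p)} .
\]
It vanishes at $p_c$ and changes sign under duality. We use $p$ and $t$
interchangeably as subscripts. The midpoint of an edge $e$ is denoted by $x_e$. Set
\[
 \kappa=\frac{4\pi}{\arccos(-\sqrt q/2)},\quad
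 \cc=\frac{(6-\kappa)(3\kappa-8)}{2\kappa},\quad
 \iota=\frac{3\kappa}8-1,\quad y=2-\iota,\quad \nu=\frac1y .
\]
We fix $q\in(2,4]$. This is the range in which $\iota<1$, or equivalently in which
the specific heat exponent $\alpha=2-2\nu$ is positive.

\subsection{The sum rule}

\begin{theorem}[Sum rule]\label{thm:main}
Fix $2<q\le4$ and an edge $e$. As $p$ tends to $p_c$ from either side,
\begin{equation}\label{eq:main}
 t^2\sum_f|x_f-x_e|^2\,\Cov_p(\omega_e,\omega_f)\longrightarrow\frac{\cc\,\nu^2}{6\pi}.
\end{equation}
Moreover, there is a length $\ell(p)\asymp L(p)$ such that, for every $s\ge0$, the limit
\[
 \mathsf C(s)=\lim_{p\to p_c}\frac{6\pi t^2}{\nu^2}
 \sum_{f:\,|x_f-x_e|>s\ell(p)}|x_f-x_e|^2\,\Cov_p(\omega_e,\omega_f)
\]
exists. The function $\mathsf C$ is continuous and non-increasing, with
$\mathsf C(0)=\cc$ and $\mathsf C(\infty)=0$.
\end{theorem}

Since there are two edges per unit area, \eqref{eq:main} is exactly
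\eqref{eq:cardy}. The function $\mathsf C$ is a $c$-function for the flow from the
critical point to the massive phases. Its monotonicity comes from the FKG
inequality rather than from reflection positivity, so $q$ need not be an integer.

Theorem~\ref{thm:main} is also an exact form of hyperscaling. Let
$S=\sum_f\Cov_p(\omega_e,\omega_f)$ be the specific heat per edge. The relation
$\alpha=2-2\nu$ of \cite{DM22} comes from the estimate $t^2SL^2\asymp1$. Replace $L$
by the second-moment correlation length of the energy, defined by
$4SL_2^2=\sum_f|x_f-x_e|^2\Cov_p(\omega_e,\omega_f)$. Then
\[
 t^2\,S\,L_2^2\longrightarrow\frac{\cc\,\nu^2}{24\pi}.
\]

Consider now the Potts model with weight $\exp(\beta\sum_eI_e)$, where
$I_{uv}=\ind_{\sigma_u=\sigma_v}$. In the Edwards--Sokal coupling, $p=1-e^{-\beta}$,
so that $dt/d\beta=1/p$, and $\Cov_p(\omega_e,\omega_f)=p^2\langle I_e;I_f\rangle_\beta$
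for $e\ne f$. We deduce the following.

\begin{corollary}
For the $q$-state Potts model on $\Z^2$,
\[
 \lim_{\beta\to\beta_c}(\beta-\beta_c)^2\sum_f|x_f-x_e|^2\langle I_e;I_f\rangle_\beta
 =\frac5{54\pi}\ \text{ if }q=3,\qquad=\frac2{27\pi}\ \text{ if }q=4 .
\]
\end{corollary}

For $q=2$, the right-hand side of \eqref{eq:main} is $1/(12\pi)$, in agreement with
the exact solution.

\subsection{Slowly varying temperature}

Let $\mathfrak f$ be the pressure per edge, so that $\mathfrak f'(t)=\phi_t[\omega_e]$.
When the temperature varies slowly in space, the logarithm of the partition
function is approximately $\sum_e\mathfrak f(t_e)$. We identify the first correction.

\begin{theorem}[Liouville action]\label{thm:liouville}
Fix $2<q\le4$. Let $G:\R^2\to(0,\infty)$ be smooth and equal to $1$ outside a compact
set, and put $t_e=t\,G(\eps x_e/\ell(p))$. Then
\[
 \lim_{\eps\to0}\lim_{p\uparrow p_c}\Big(\log\phi_p\big[e^{\sum_e(t_e-t)\omega_e}\big]
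 -\sum_e\big(\mathfrak f(t_e)-\mathfrak f(t)\big)\Big)
 =-\frac{\cc}{24\pi}\int_{\R^2}|\nabla\log G^{-\nu}|^2 .
\]
\end{theorem}

Note that $G^{-\nu}$ is the profile of the local correlation length.

\subsection{Strategy and relation to earlier work}

We do not construct a stress tensor. Instead, we compute a single free energy in
two ways. The exponential map sends a strip at constant temperature to a
half-plane in which the temperature decays like $|x|^{-y}$. Deep in the massive
regime, both free energies consist of a bulk term, a boundary term and a constant.
In the strip, the constant is the Casimir term of the critical model, which is
proportional to $\cc$. In the half-plane, it is a gradient term, which is
proportional to the left-hand side of \eqref{eq:main}.

Treating the mass as a space-dependent field in order to match the conformal
anomaly is an idea of Komargodski and Schwimmer \cite{KS11,Kom12}. The Casimir
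term was predicted in \cite{BCN86,Aff86}. To make the comparison rigorous, we need
the temperature perturbation to be conformally covariant. We obtain this from a
ratio limit theorem for the influence of boundary conditions, following the scheme
used in \cite{GPS13} for pivotal measures. For $q>1$, influences are differences of
probabilities, so the coupling argument of \cite{GPS13} is not available. We
replace it by a contraction argument for signed measures, built on the flower
domains of \cite{DM22}.

The external inputs are stated in Section~\ref{sec:prelim}. Those on conformal
invariance and on the value of $\iota$ are recent preprints
\cite{OAI26,Pei26,CDH26}. Let us also mention the proof in \cite{KF26} of an
entropic $c$-theorem. It concerns continuum quantum field theories satisfying
suitable axioms, and is of a different nature.

\subsection{Open questions}

For $q\le2$, the rescaled number of open edges has a diverging variance, and
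Section~\ref{sec:field} breaks down. We do not treat this range.

\begin{question}
Prove \eqref{eq:main} for $1<q<2$.
\end{question}

\begin{question}
Compute the limit of $t^2SL^2$ for the true correlation length $L$. Its value is
predicted from the integrability of the scaling limit \cite{DC98}.
\end{question}

\subsection*{Organisation of the paper}

Section~\ref{sec:prelim} lists the known results that we use.
Section~\ref{sec:ratio} proves the ratio limit theorem, and
Section~\ref{sec:field} deduces conformal covariance off criticality.
Section~\ref{sec:casimir} computes the Casimir term, and
Section~\ref{sec:gradient} the gradient term. The two are compared in
Section~\ref{sec:proof}.

\subsection*{Conventions on constants}

The letters $c,C$ and the signs $\lesssim,\asymp$ refer to positive constants that
depend on $q$ and on the parameters declared to be fixed, but never on the scale.
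Integer parts are omitted, and $\La_r=[-r,r]^2$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Crossing estimates and shielding}

We freely use the FKG inequality, the spatial Markov property, duality, and
monotonicity in the edge parameters and in the boundary conditions. We write RSW
for the crossing estimates of \cite{DST17}, see also \cite[Theorem~2.1]{DM22}, and
for their usual consequences. Paths that must reach the boundary will always be
open paths ending on wired arcs or dual paths ending on free arcs, so that the
constructions are valid for $q=4$.

Two ordered measures can be coupled by revealing edges one at a time in two
configurations $\omega\le\omega'$. At any stopping time, each configuration has, on
the unrevealed edges, the random-cluster law with the induced boundary conditions
\cite[Proposition~2.6]{DM22}.

Let $X$ and $Y$ be disjoint sets of edges. An open or dual path \emph{shields} $Y$
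from $X$ if it separates them and, given its presence, the configuration on the
side of $Y$ does not depend on the side of $X$. The next lemma is standard.

\begin{lemma}[Shielding]\label{lem:shield}
Suppose that, whatever the conditions on $X$ and $Y$, a shielding dual path exists
with probability at least $c_0$. Then any two laws on $Y$ obtained by prescribing
the edges of $X$, or the wirings along $X$, have mutual densities at most
$c_0^{-2}$. The same holds for open paths.
\end{lemma}

\begin{proof}
Let $\psi_0$ be the measure in which $X$ is closed, and $\psi$ any other one. The
density of $\psi$ with respect to $\psi_0$ on $Y$ is increasing, so it is extremal
when $Y$ is entirely closed or entirely open. Given the shielding path closest to
$X$, the law on $Y$ is dominated by $\psi_0$. Hence
$\psi[Y\text{ closed}]\ge c_0\psi_0[Y\text{ closed}]$ and
$c_0\psi[Y\text{ open}]\le\psi_0[Y\text{ open}]$. The second case is dual to the first.
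\end{proof}

\subsection{The mixing rate}

Let $e_0$ be an edge at the origin and $\mathcal C(Q)$ the event that the quad $Q$
is crossed. Following \cite{DM22}, set
\[
 \Delta_p(R)=\phi^1_{\La_R,p}[\omega_{e_0}]-\phi^0_{\La_R,p}[\omega_{e_0}],\qquad
 \Delta(r,R)=\phi^1_{\La_R}[\mathcal C(\La_r)]-\phi^0_{\La_R}[\mathcal C(\La_r)].
\]
A quad is \emph{$\eta$-regular at scale $R$} if it is a union of boxes of a grid of
mesh $\eta R$, with its four marked points on this grid. A \emph{flower domain} on
$\La_r$ is a simply connected domain containing $\La_r$, whose boundary is cut by
points of $\partial\La_r$, called \emph{tips}, into alternately primal and dual
\emph{petals}. It is \emph{$\eta$-well-separated} if the tips are at mutual distance
more than $\eta r$. Boundary conditions are \emph{coherent} if each primal petal is
wired and each dual petal is free. They are then described by a partition $\pi$ of
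the primal petals.

\begin{theorem}[\cite{DM22}]\label{thm:DM}
The following holds for $1\le r\le R/4$.
\begin{itemize}
\item[(a)] $\Delta(r)\Delta(r,R)\asymp\Delta(R)$ and $\Delta(R)\asymp\Delta(2R)$.
\item[(b)] The critical measures on $\La_R$ with any two boundary conditions can be
coupled so as to induce the same boundary conditions on $\La_r$, except with
probability $O(\Delta(r,R))$. The same holds for measures on $\Z^2\setminus\La_r$
and the boundary conditions that they induce on $\Z^2\setminus\La_R$.
\item[(c)] Let $\pi\le\pi'$ be distinct coherent boundary conditions on an
$\eta$-well-separated flower domain $\calF$ on $\La_R$. If $Q$ is an $\eta$-regular
quad at scale $r$ contained in $\La_r$, then
$\phi_\calF^{\pi'}[\mathcal C(Q)]-\phi_\calF^{\pi}[\mathcal C(Q)]\asymp\Delta(r,R)$.
For $Q\subset\La_{R/2}$ at scale $R/2$ the difference is of order $1$, and for
$\omega_{e_0}$ it is of order $\Delta(R)$. The constants depend on $\eta$.
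\item[(d)] For $p\neq p_c$ and $L=L(p)$, one has $|t|L^2\Delta(L)\asymp1$, and
$\Delta_p(R)\asymp\Delta(R)$ for $R\lesssim L$. For edges at distance $d$,
\[
 0\le\Cov_p(\omega_e,\omega_f)\lesssim\Delta(d\wedge L)^2e^{-cd/L}.
\]
If $p<p_c$, then $\phi^1_{\La_R,p}[\La_L\leftrightarrow\partial\La_R]\lesssim e^{-cR/L}$.
\end{itemize}
\end{theorem}

See Theorems 1.3, 1.6, 1.11, 3.6, 4.1 and 4.8, Propositions 2.9 and 2.12, and Lemma
5.3 of \cite{DM22}. We also use the value of the exponent.

\begin{theorem}[\cite{Pei26} for $q<4$, building on \cite{LWZ25}; \cite{CDH26} for $q=4$]
\label{thm:iota}
$\Delta(R)=R^{-\iota+o(1)}$ as $R\to\infty$.
\end{theorem}

\subsection{Conformal invariance}

\begin{theorem}[{\cite[Theorem 1.1]{OAI26}}]\label{thm:CI}
Let $1\le q\le4$ and $p=p_c$. In a Jordan domain approximated uniformly by lattice
polygons, the Dobrushin interface converges as a curve to chordal
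$\mathrm{SLE}_\kappa$. In the plane, the collection of all loops converges to the
nested whole-plane $\mathrm{CLE}_\kappa$, in the sense that macroscopic loops can be
matched at small uniform distance.
\end{theorem}

We need a version with free boundary conditions. As in \cite{Pei26}, we create them
by conditioning on a loop.

\begin{corollary}\label{cor:CI}
Let $D$ be a Jordan domain with approximations $D_\delta\subset\delta\Z^2$, and let
$Q_1,\dots,Q_k$ be piecewise smooth quads compactly contained in $D$. Under
$\phi^0_{D_\delta}$, the vector $(\ind_{\mathcal C(Q_i)})_i$ converges in law, and the
limit is conformally invariant.
\end{corollary}

\begin{proof}
Give each loop a type, primal or dual, according to the cluster on its inner side.
Types alternate with nesting. By self-duality, the remaining global choice is an
independent fair coin in the limit. Crossings are functions of the loops and their
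types: either an arc of a loop traverses the quad, or the arcs leave a region
touching its four sides, whose type decides the crossing. By RSW, these functions
are almost surely continuous in the limit, and stable under small perturbations of
the quad; compare \cite[Section~2.3]{GPS13}.

It suffices to treat an intersection $A$ of crossing events. Let $P(U)$ be its
probability for the nested $\mathrm{CLE}_\kappa$ in $U$ whose outer region is dual.
This quantity is conformally invariant, and continuous in $U$ for the
Carath\'eodory topology. Take Jordan domains $D^-\Subset D^+$ that contain the
quads. With $\phi$-probability bounded from below, some loop of dual type in
$D^+\setminus D^-$ surrounds $D^-$. Inside the outermost such loop, the boundary
conditions are free. The conditional probability of $A$ therefore lies between
$\phi^0_{D^-_\delta}[A]$ and $\phi^0_{D^+_\delta}[A]$. By Theorem~\ref{thm:CI} and the
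Markov property of the whole-plane $\mathrm{CLE}$ \cite{KW16,GMQ21}, for generic
$D^\pm$ it converges to an average of $P(U)$ over domains $D^-\subset U\subset D^+$.
Taking both $D^\pm$ just inside $D$, and then both just outside, gives
$\phi^0_{D_\delta}[A]\to P(D)$.
\end{proof}

\section{A ratio limit theorem for boundary influences}\label{sec:ratio}

In this section $p=p_c$. We consider signed measures $\mu$ of total mass zero on the
set of boundary conditions on $\La_R$, and call $R$ the \emph{scale} of $\mu$. Let
$\|\mu\|$ be the mass of the positive part of $\mu$, and let $[\xi]$ be the Dirac mass
at $\xi$. For $r\le R$, let $\mu|_r$ be the integral against $\mu(d\xi)$ of the law of
the boundary conditions induced on $\La_r$ under $\phi^\xi_{\La_R}$. The
\emph{weight} of $\mu$ is
\[
 \ww(\mu)=\int\phi^\xi_{\La_R}[\omega_{e_0}]\,\mu(d\xi).
\]
Observe that $\ww(\mu|_r)=\ww(\mu)$ and $|\ww(\mu)|\le\Delta(R)\|\mu\|$. Moreover,
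$\|\mu|_r\|\lesssim\Delta(r,R)\|\mu\|$ by Theorem~\ref{thm:DM}(b). We show that, to
leading order, $\mu|_r$ only depends on the weight.

\begin{theorem}\label{thm:ratio}
There exist $\theta>0$ and signed measures $\sigma_r$ with
$\|\sigma_r\|\lesssim1/\Delta(r)$ such that, for every $\mu$ at scale $R\ge r$,
\[
 \big\|\mu|_r-\ww(\mu)\,\sigma_r\big\|\lesssim(r/R)^\theta\,\Delta(r,R)\,\|\mu\| .
\]
\end{theorem}

Write $\mu\succeq0$ if $\mu$ gives a non-negative integral to every increasing
function. This property is preserved by $\mu\mapsto\mu|_r$. The key point is that any
$\mu\succeq0$ that survives for one scale dominates a fixed reference measure. The
proof adapts ideas from \cite[Sections 3 and 4]{DM22} to arbitrary pairs of ordered
boundary conditions.

\subsection{Perturbations near the tips}

Let $\pi$ be coherent boundary conditions on a flower domain on $\La_r$. An
\emph{$s$-perturbation} of $\pi$ is obtained by adding wirings as follows. For each
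tip $a$, the added wirings only involve the primal petal ending at $a$ and the
boundary vertices in $\partial\La_r\cap\La_s(a)$.

\begin{lemma}\label{lem:tip}
Fix $\eta>0$ and let $\calF$ be $\eta$-well-separated. Replacing $\pi$ by an
$s$-perturbation changes the law of the boundary conditions induced on $\La_{r/2}$
by $O((s/r)^c)$ in total variation.
\end{lemma}

\begin{proof}
The number of tips is bounded, so we may treat them one at a time. Fix a tip $a$,
and let $P$ and $P^*$ be the primal and dual petals that end there. For
$2s\le u\le\eta r/2$, let $\gamma_u$ be the crosscut of $\calF$ along $\partial\La_u(a)$
that enters $\La_r$. It separates $a$ from the origin and from the other tips, so it
runs from $P$ to $P^*$. We claim that any two boundary conditions on $\gamma_u$,
possibly with wirings to $P$, can be coupled to induce the same boundary conditions
on $\gamma_{16u}$ with probability at least $c$. Iterating the claim proves the lemma.

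Let $Y$ be the set of edges beyond $\gamma_{8u}$. Let $I$ be the set of edges between
$\gamma_{4u}$ and $\gamma_{5u}$ that lie on the same side of the segment $[a,0]$ as
$P^*$. By RSW, with probability at least $c$ a dual path from $P^*$ to $P^*$
surrounds $I$ between $\gamma_{2u}$ and $\gamma_{7u}$. By Lemma~\ref{lem:shield},
conditioning $I$ to be open changes the law on $Y$ by a density bounded above and
below. Once $I$ is open, an open path joins $I$ to $P$ with probability at least $c$,
and shields $Y$ from $\gamma_u$. A second application of Lemma~\ref{lem:shield} shows
that the two laws on $Y$ have bounded mutual densities.

With probability at least $c$, the cluster of $P$ is the only one that crosses from
$\gamma_{8u}$ to $\gamma_{16u}$. Indeed, once this cluster is revealed, what remains of
the region has two free sides, which can be joined by a dual path. We may thus
couple the two configurations so that, with probability at least $c$, they agree on
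$Y$ and this event occurs. They then induce the same boundary conditions on
$\gamma_{16u}$.
\end{proof}

\subsection{Surviving influences are visible on crossings}

Fix $\xi\le\xi'$ on $\La_R$, and write
$\gap(Q)=\phi^{\xi'}_{\La_R}[\mathcal C(Q)]-\phi^\xi_{\La_R}[\mathcal C(Q)]$.

\begin{lemma}\label{lem:visible}
For every $\eps>0$, there exist $\eta,c>0$ such that the following holds for $R$
large. If $\|([\xi']-[\xi])|_{R/5}\|\ge\eps$, then $\gap(Q)\ge c$ for some quad
$Q\subset\La_{R/2}\setminus\La_{R/10}$ that is $\eta$-regular at scale $R$.
\end{lemma}

\begin{proof}
We choose small constants $\eta_0\gg\eta_1\gg\eta_2$, in this order. Let
$r=(\frac12-\eta_0)R$, and let $A$ be the set of edges of $\La_{R/2}$ not in $\La_r$.
Couple $\omega\le\omega'$ in three steps.
\begin{enumerate}
\item Reveal the edges outside $\La_{R/2}$.
\item Reveal the interfaces of $\omega$ that start on $\partial\La_{R/2}$, stopping each
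one if it hits $\partial\La_r$. If one of them does, this defines a flower domain $\calF$
on $\La_r$. Reveal all the edges outside $\calF$. The set $\calF\cap A$ splits into
\emph{pockets}, each bounded by a petal and by an arc of $\partial\La_r$, its
\emph{mouth}.
\item The edges crossed by the dual petals are closed in $\omega$, but some may be
open in $\omega'$. Reveal the $\omega'$-clusters of these edges inside the pockets of
the dual petals.
\end{enumerate}
An edge crossed by a dual petal is adjacent to an explored interface. One of its
endpoints is therefore connected to $\partial\La_{R/2}$ in $\omega\cap A$. Hence every
cluster revealed in Step 3 is connected to $\partial\La_{R/2}$ in $\omega'\cap A$.

Let $T$ be the event that the following three properties hold.
\begin{itemize}
\item[(T1)] Neither $\omega'$ nor the dual of $\omega$ has a path in $A$ of diameter $R/100$.
\item[(T2)] The domain $\calF$ exists and is $\eta_1$-well-separated.
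\item[(T3)] In each of $\omega\cap A$ and $\omega'\cap A$, no two distinct clusters of
diameter at least $\eta_1R/4$ meet $\partial\La_r$ within distance $2\eta_2R$ of each other.
\end{itemize}
We may arrange that $\mathbb P[T^c]\le\eps/4$. For (T1) this is RSW in a thin annulus,
and (T1) implies that $\calF$ exists. The separation in (T2) is
\cite[Lemma~3.2]{DM22}. Property (T3) follows from the boundary three-arm estimate
that proves this lemma.

Let $B$ be the event that a cluster of Step 3 meets the mouth of its pocket at
distance more than $\eta_2R$ from the tips. Cut $\partial\La_r$ into arcs $J$ of length
$\eta_2R/2$. Let $Q_J$ be the part of $A$ within distance $R/50$ of $J$, seen as a quad
to be crossed from $J$ to $\partial\La_{R/2}$. On $B\cap T$, take the arc $J$ that
contains the meeting point. Then $Q_J$ is crossed in $\omega'$, by (T1). It is not
crossed in $\omega$, since $J$ lies in the mouth of a dual petal. Thus
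\[
 \mathbb P[B\cap T]\le\textstyle\sum_J\gap(Q_J).
\]

Suppose that $B$ fails and that (T2) holds. In the pocket of each dual petal,
consider the unexplored component that contains the middle of the mouth. It is
bounded by a dual path of $\omega'$ whose ends are within $\eta_2R$ of the tips.
Prolong this path along $\partial\La_r$ to the tips, and use it in place of the dual
petal. This defines a flower domain $\calF'$ with the same tips and primal petals as
$\calF$. Reveal all the edges outside $\calF'$. Let $\pi\le\pi'$ be the partitions of
the primal petals induced by $\omega$ and $\omega'$.

In both configurations, a vertex of a dual petal of $\calF'$ can be wired to another
vertex only if it lies on $\partial\La_r$ within $\eta_2R$ of a tip. Under (T3), the
cluster of such a vertex either has diameter less than $\eta_1R/4$, or contains the
primal petal ending at that tip. In the second case, the connection can be made
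with revealed edges, since the unrevealed part of a dual pocket is sealed off and a
primal pocket is attached to its own petal only. Let $H$ be the event that $\calF'$
is defined and that the induced boundary conditions are $\eta_2R$-perturbations of
$\pi$ and $\pi'$. This event depends only on the revealed edges, and we have just
seen that it contains $T\setminus B$.

We now apply Lemma~\ref{lem:tip}, with $\eta_2$ small. On $H\cap\{\pi=\pi'\}$, the
conditional laws of the boundary conditions on $\La_{R/5}$ are within $\eps/4$ of each
other. Fix a square $Q_0\subset\La_{R/5}\setminus\La_{R/10}$ of side $R/20$. On
$H\cap\{\pi\neq\pi'\}$, Theorem~\ref{thm:DM}(c) shows that the conditional
probabilities of $\mathcal C(Q_0)$ differ by at least some $c(\eta_1)>0$. Altogether,
\[
 \eps\le\frac\eps2+\sum_J\gap(Q_J)+\frac{\gap(Q_0)}{c(\eta_1)} .
\]
The number of quads and their regularity depend only on $\eps$.
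\end{proof}

\subsection{Domination of a reference measure}

Let $\rho=R/100$. Explore the interfaces inwards and outwards from the middle of the
annulus $\La_{4\rho}\setminus\La_{2\rho}$, and call $Z$ the outcome. With
$\phi$-probability at least $c$, it is a \emph{double four-petal flower domain}
\cite[Lemma~3.4]{DM22}. This means that the inner and outer unexplored regions
$\calF_{\rm in}$ and $\calF_{\rm out}$ have four $\frac12$-well-separated petals each,
joined in pairs by paths of the corresponding type. In this case, let $\mu_Z^+$
and $\mu_Z^-$ be the laws of the boundary conditions induced on $\La_\rho$ by the
measures on $\calF_{\rm in}$ in which the two primal petals are, respectively, wired
and not wired together. Otherwise set $\mu^\pm_Z=0$. Define
\[
 \mu^*_\rho=\phi\big[\mu^+_Z-\mu^-_Z\big].
\]
Then $\mu_\rho^*\succeq0$ and $\|\mu^*_\rho\|\le1$, while $\ww(\mu^*_\rho)\asymp\Delta(\rho)$ by
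Theorem~\ref{thm:DM}(c).

\begin{lemma}\label{lem:dominate}
For every $\eps>0$, there exists $c>0$ such that, for $\rho$ large and every
$\mu\succeq0$ at scale $100\rho$,
\[
 \|\mu|_\rho\|\ge\eps\|\mu\|\quad\Longrightarrow\quad\mu|_\rho\succeq c\,\|\mu\|\,\mu^*_\rho .
\]
\end{lemma}

\begin{proof}
By Strassen's theorem, $\mu/\|\mu\|$ is an average of measures $[\xi']-[\xi]$ with
$\xi\le\xi'$. A proportion at least $\eps/2$ of them satisfy the hypothesis with
$\eps/2$. It therefore suffices to treat $\mu=[\xi']-[\xi]$. Let $Q$ be given by
Lemma~\ref{lem:visible}.

We follow the proof of \cite[Proposition~3.9]{DM22}. Let $Q^+$ be obtained by
attaching thin flaps to the two arcs of $Q$ that a crossing must join, and $Q^-$ by
attaching them to the two other arcs. By \cite[Lemma~3.12]{DM22} and
Lemma~\ref{lem:shield}, we may choose the width of the flaps to be a fixed multiple
of $R$ in such a way that any increasing coupling satisfies
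\[
 \mathbb P[\omega'\in\mathcal C(Q^+),\ \omega\notin\mathcal C(Q^-)]\ge\gap(Q)/2 .
\]
Explore the lowest crossing $\Gamma^+$ of $Q^+$ in $\omega'$, and then the right-most
dual crossing $\Gamma^-$ of $Q^-$ in $\omega$. Both are found with probability at least
$\gap(Q)/2$. In each of the four flaps, one side of the path is still unexplored.

Next, explore $Z$ in $\omega$. As $\La_{8\rho}$ was untouched, the conditional law of
$Z$ is at least $c$ times its law under $\phi$. Suppose that $Z$ is a double
four-petal flower domain, and reveal the rest of $\calF_{\rm out}$. By RSW in four
disjoint corridors, the following happens with probability at least $c$: the two
primal petals of $\calF_{\rm out}$ are joined in $\omega'$ to the two ends of $\Gamma^+$,
and the two dual petals are joined in the dual of $\omega$ to the two ends of
$\Gamma^-$. The primal petals of $\calF_{\rm in}$ are then wired together in $\omega'$
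but not in $\omega$. For an increasing function $F$ of the boundary conditions on
$\La_\rho$, such an outcome contributes at least $\mu^+_Z(F)-\mu_Z^-(F)$ to
$\mu|_\rho(F)$. All other outcomes contribute non-negative amounts.
\end{proof}

\subsection{Contraction: proof of Theorem~\ref{thm:ratio}}

The argument is in the spirit of Harris' ergodic theorem \cite{HM11}. For $\mu$ at
scale $R$, put $m(\mu)=\Delta(R)\|\mu\|$. Let $\mu\succeq0$ be at scale $100\rho$, with
$\rho$ large. We record two consequences of Lemma~\ref{lem:dominate}. The first is
\begin{equation}\label{eq:LY}
 m(\mu|_\rho)\le\tfrac14m(\mu)+C\,\ww(\mu).
\end{equation}
Indeed, fix $\eps$ such that $\eps\Delta(\rho)\le\Delta(100\rho)/4$ for all $\rho$. If
$\|\mu|_\rho\|<\eps\|\mu\|$, the first term suffices. Otherwise, the lemma gives
$\ww(\mu)\gtrsim\Delta(\rho)\|\mu\|\ge m(\mu|_\rho)$. The second is that, for every $a>0$,
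there is $c(a)\in(0,1)$ such that
\begin{equation}\label{eq:doeblin}
 \ww(\mu)\ge a\,m(\mu)\quad\Longrightarrow\quad
 \mu|_\rho\succeq c(a)\,\frac{\ww(\mu)}{\ww(\mu^*_\rho)}\,\mu^*_\rho .
\end{equation}
Indeed, the hypothesis and the bound $\ww(\mu)\le\Delta(\rho)\|\mu|_\rho\|$ give
$\|\mu|_\rho\|\gtrsim a\|\mu\|$, and $\|\mu\|\gtrsim\ww(\mu)/\ww(\mu_\rho^*)$.

Let $\mu_0,\mu_0'\succeq0$ be at scale $R$ and have equal weights. We construct
$\mu_j,\mu_j'\succeq0$ at scale $R_j=100^{-j}R$, with a common weight $w_j$, such that
$\mu_j-\mu_j'=(\mu_0-\mu_0')|_{R_j}$. Write $m_j=m(\mu_j)+m(\mu_j')$. At each step, we
pass both measures to the next scale. We then subtract from both the measure on the
right of \eqref{eq:doeblin}, provided that $w_j\ge am_j$. Whatever the value of $a$,
a subtraction increases $m$ by $O(w_j)$. Hence \eqref{eq:LY} gives
$m_{j+1}\le m_j/4+C_1w_j$, with $C_1$ independent of $a$. Choose $a=1/(4C_1)$. Then
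\[
 w_{j+1}=(1-c(a))w_j\ \text{ if }w_j\ge am_j,\qquad
 w_{j+1}=w_j\text{ and }m_{j+1}\le m_j/2\ \text{ otherwise}.
\]
In both cases, $w_j+\frac{c(a)}{2C_1}m_j$ is multiplied by at most a constant smaller
than $1$. We deduce that, for some $\theta>0$ and all $r\le R$,
\[
 \|(\mu_0-\mu_0')|_r\|\lesssim(r/R)^\theta\Delta(r,R)\,(\|\mu_0\|+\|\mu_0'\|).
\]

Apply this to $\mu_0=[\xi]-[0]$ and $\mu_0'=\ww(\mu_0)([1]-[0])/\Delta(R)$, and integrate
over $\xi$. This gives the theorem, with $\sigma_{R,r}=([1]-[0])|_r/\Delta(R)$ in place
of $\sigma_r$. Now take $R'>R$ and apply this version to $\mu=\sigma_{R',R}$, which has
weight $1$ and norm $O(1/\Delta(R))$. We get
$\|\sigma_{R',r}-\sigma_{R,r}\|\lesssim(r/R)^\theta/\Delta(r)$. Hence $\sigma_{R,r}$ converges,
as $R\to\infty$, to a measure $\sigma_r$ with the required properties.\hfill$\square$

\medskip
Define the \emph{energy} of an edge by $E_e=\frac12-\omega_e$, so that $\phi[E_e]=0$.

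\begin{corollary}\label{cor:charge}
There is a linear, translation invariant functional $\ch$ on local functions, with
$\ch(E_e)=1$ for every $e$, that has the following property. If $X$ depends on
$\La_r$ and $G\supset\La_R$ with $R\ge4r$, then $|\ch(X)|\lesssim\phi[|X|]/\Delta(r)$ and
\[
 \big|\phi^\xi_G[X]-\phi[X]-\ch(X)\,\phi^\xi_G[E_{e_0}]\big|
 \lesssim(r/R)^\theta\Delta(r,R)\,\phi[|X|].
\]
\end{corollary}

\begin{proof}
Set $\ch(X)=-\int\phi^\zeta_{\La_{2r}}[X]\,\sigma_{2r}(d\zeta)$. The integrand is
$O(\phi[|X|])$ by Lemma~\ref{lem:shield}. The estimate is Theorem~\ref{thm:ratio} for
the difference between the laws induced on $\La_R$ by $\phi^\xi_G$ and by $\phi$. By
duality, $\phi^0_G[E_{e_0}]\asymp\Delta(R)$ whenever $\La_R\subset G\subset\La_{4R}$. Thus
$\ch(X)$ is the limit of $(\phi^0_G[X]-\phi[X])/\phi^0_G[E_{e_0}]$ along such graphs. In
particular, it does not depend on $r$. Two adjacent edges are exchanged by a
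symmetry of the lattice. Choosing $G$ invariant under this symmetry shows that
$\ch(E_e)$ does not depend on $e$. The limit is therefore unchanged if $e_0$ is
replaced by another edge, which gives translation invariance.
\end{proof}

\section{Conformal covariance off criticality}\label{sec:field}

From now on, we work on $\delta\Z^2$. Domains are Jordan domains with a piecewise
analytic boundary without cusps, and are approximated within $O(\delta)$. Test
functions are bounded, compactly supported and almost everywhere continuous.

\subsection{Normalisation}

For a quad $(Q;a,b,c,d)$, let
$X_Q=1-\ind_{(ab)\leftrightarrow(cd)}-\ind_{(bc)\leftrightarrow(da)}$, where connections are
in $Q$. This variable is odd under duality, so $\phi[X_Q]\to0$ as $\delta\to0$. Let
$u(R)\asymp\Delta(R)$ be the expectation of $E_{e_0}$ in the disc of radius $R$ of
$\Z^2$, with free boundary conditions. Let $b(r)$ be the limit of the expectation of
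$X_Q$ in the unit disc with free boundary conditions, where $Q$ is a centred square
of small side $r$. By Corollary~\ref{cor:CI}, it exists and does not depend on the
orientation of $Q$. By Theorem~\ref{thm:DM}(c) and duality,
$b(r)\asymp\Delta(r/\delta,1/\delta)$ for small $\delta$.

Apply Corollary~\ref{cor:charge} in the disc of radius $s$. For any square $Q$ of
side $r$, this gives
\begin{equation}\label{eq:b}
 u(s/\delta)\,\ch(X_Q)=b(r/s)\big(1+O((r/s)^\theta)\big)+o_\delta(1).
\end{equation}
Divide by the same identity for $s=1$, and let $\delta$ and then $r$ tend to $0$. We
find that $u(s/\delta)/u(1/\delta)$ and $b(r/s)/b(r)$ converge to a common limit. Thus
$u$ is regularly varying, and the limit is $s^{-\iota}$ by Theorem~\ref{thm:iota}. Fix
$\iota'\in(\iota,1)$. Potter's bounds yield
\begin{equation}\label{eq:potter}
 (r/R)^{\iota'}\lesssim\Delta(r,R)\lesssim(r/R)^{\iota/2}.
\end{equation}

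Choose a continuous increasing function $a_\delta\sim\delta^2/(2u(1/\delta))$. It is
regularly varying with index $y$, and $L\asymp1/\delta$ when $|t|\asymp a_\delta$. The
length in Theorem~\ref{thm:main} is $\ell(p)=1/\delta$, where $a_\delta=|t|$. Set
\[
 N(g)=a_\delta\sum_eg(x_e)E_e .
\]
Let $\phi^\xi_{D,g}$ be the measure $\phi^\xi_{D_\delta}$ tilted by $e^{N(g)}$. This is the
random-cluster measure with reduced temperatures $t_e=-a_\delta g(x_e)$. We call $g$
the \emph{profile}.

\begin{lemma}\label{lem:moment}
Fix $K$. Suppose that $|g|\le K$ on $B(z,3)$, and that $|h|\le K\ind_{B(z,1)}$. Let $d_e$
be the distance from $x_e$ to $\partial D$, truncated to $[\delta,1]$. Then
\[
 \big|\phi^\xi_{D,g}[N(h)]\big|+\big|\log\phi^\xi_{D,g}[e^{N(h)}]\big|
 \lesssim\delta^2\sum_e|h(x_e)|\,d_e^{-\iota'} .
\]
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:DM}(d) and \eqref{eq:potter},
$\frac d{dt}\phi_t[\omega_e]\lesssim L^2\Delta(L)^2\asymp\Delta(L)/|t|$. Integrating from $0$ gives
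$|\phi_t[E_e]|\lesssim\Delta(L(t))$. Now compare $\phi^\xi_{D,g}$ with the wired and free
measures at $t=\pm Ka_\delta$ in a box of size of order $d_e$ around $e$. This gives
$|\phi^\xi_{D,g}[E_e]|\lesssim\Delta(d_e/\delta)\lesssim u(1/\delta)d_e^{-\iota'}$, hence the first
bound. The second follows by integrating the first along $g+sh$ for $s\in[0,1]$.
\end{proof}

Since $\iota'<1$, the right-hand side is bounded. In particular, $N(h)$ has bounded
exponential moments of all orders.

\subsection{Convergence of the energy field}

For a conformal map $\Phi:D\to D'$, define the \emph{transport} $\tilde g$ of $g$ by
$\tilde g(\Phi(z))\,|\Phi'(z)|^y=g(z)$.

\begin{theorem}\label{thm:field}
Under $\phi^0_{D_\delta}$, the variable $N(g)$ converges in law. If $\tilde g$ is
bounded, the limit is the same as that of $N(\tilde g)$ under $\phi^0_{D'_\delta}$.
\end{theorem}

\begin{proof}
If $h$ is bounded and small in $L^1$, then $N(h)$ is small in probability by
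Lemma~\ref{lem:moment}. We may therefore assume that $g$ is continuous and compactly
supported in $D$. Tile its support by squares $S_i$ of side $r$ and centres $z_i$. Put
$Q_i=\Phi(S_i)$ and
\[
 Y_i=N(\tilde g\ind_{Q_i})-\frac{r^2g(z_i)}{b(r)}\big(X_{Q_i}-\phi[X_{Q_i}]\big).
\]
Below, $o(1)$ tends to $0$, uniformly in $i$, when $\delta\to0$ and then $r\to0$. We claim
that
\begin{equation}\label{eq:L2}
 \phi\big[(\textstyle\sum_iY_i)^2\big]=o(1).
\end{equation}

First, $\phi[Y_i^2]^{1/2}\lesssim r^2/b(r)$, because $\Cov(\omega_e,\omega_f)\lesssim\Delta(d)^2$ for
edges at lattice distance $d$, and $2\iota'<2$. Second,
\[
 u(1/\delta)\,\ch\big(N(\tilde g\ind_{Q_i})\big)=\int_{Q_i}\tilde g+o(1)r^2
 =r^2\big(g(z_i)|\Phi'(z_i)|^\iota+o(1)\big).
\]
The quad $Q_i$ is within distance $O(r^2)$ of a square $\hat Q_i$ of side
$r|\Phi'(z_i)|$. By RSW, $\phi[X_{Q_i}\ne X_{\hat Q_i}]=o(1)$. The bound on $\ch$ in
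Corollary~\ref{cor:charge}, \eqref{eq:b} and the regular variation of $b$ give
$u(1/\delta)\ch(X_{Q_i})=b(r)(|\Phi'(z_i)|^\iota+o(1))$. The two contributions cancel, so
\[
 u(1/\delta)\,\ch(Y_i)=o(1)\,r^2 .
\]

Let $d=r\vee|\Phi(z_i)-\Phi(z_j)|$, and extend $b$ by a constant to distances of order
one. Suppose that $d\ge Cr$, and consider the box of radius $d/10$ around $Q_i$. By
Corollary~\ref{cor:charge}, the expectation of $Y_i$ in this box varies with the
boundary conditions by at most a constant times $(o(1)+(r/d)^\theta)\,r^2/b(d)$. By
Theorem~\ref{thm:DM}(b), conditioning on the configuration in $Q_j$ changes the law of
these boundary conditions by $O(b(r)/b(d))$. As $Y_j$ is centred,
\[
 |\phi[Y_iY_j]|\lesssim\big(o(1)+(r/d)^\theta\big)\frac{r^4}{b(d)^2}
 \lesssim\big(o(1)+(r/d)^\theta\big)\,r^4d^{-2\iota'} .
\]
For $d\le Cr$, the same bound follows from the Cauchy--Schwarz inequality. Summing
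over $i$ and $j$ proves \eqref{eq:L2}.

On compact subsets of $D'$, the measure $\phi^0_{D'_\delta}$ has a bounded density with
respect to $\phi$, by Lemma~\ref{lem:shield}. Hence, under $\phi^0_{D'_\delta}$, the
variable $N(\tilde g)$ is approximated in probability by
$\sum_ir^2g(z_i)X_{\Phi(S_i)}/b(r)$. By Corollary~\ref{cor:CI}, this sum converges in
law as $\delta\to0$, to a limit that does not depend on $\Phi$. Both assertions follow.
\end{proof}

Convergence holds jointly in several test functions, by linearity. Thanks to
Lemma~\ref{lem:moment}, we may define
\[
 W_D(g)=\lim_{\delta\to0}\log\phi^0_{D_\delta}[e^{N(g)}],\qquad
 \langle h\rangle_{D,g}=\lim_{\delta\to0}\phi^0_{D,g}[N(h)]=\partial_sW_D(g+sh)|_{s=0}.
\]
Both quantities are invariant under conformal maps, when $g$ and $h$ are transported.
By the symmetries of the lattice, they are also invariant under reflections.

\section{The Casimir term}\label{sec:casimir}

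Let $Z_k$ be the partition function, with free boundary conditions and weights
$(\sqrt qe^t)^{|\omega|}q^{k(\omega)}$, of the rectangle with $Tn$ columns and $kn$ rows.
Set $\calD_n(T,t)=\log(Z_1Z_3/Z_2^2)$. Bulk and boundary terms cancel in this
combination.

\begin{proposition}\label{prop:casimir}
Uniformly in $T\ge10$, the following holds.
\begin{itemize}
\item[(i)] $\limsup_{n\to\infty}|\calD_n(T,0)-\pi\cc T/72|\le C$.
\item[(ii)] If $t<0$ and $n\ge CL(t)$, then $0\le\calD_n(T,t)\le CTe^{-cn/L(t)}$.
\end{itemize}
\end{proposition}

\begin{proof}
Rescale by $1/n$ and let $U_j=(0,T)\times(j,3)$. Let $\calK$ be the event that all the
edges with an endpoint in $U_2$ are closed. The quantity $k(j)=\phi^0_{U_j,t}[\calK]$ is
non-decreasing in $j$, and
\[
 \calD_n(T,t)=\log k(1)-\log k(0).
\]

For (ii), condition $\phi^0_{U_0,t}$ on the lowest dual horizontal crossing of
$(0,T)\times(1,2)$. Given that it exists, $\calK$ has probability at least $k(1)$. By
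Theorem~\ref{thm:DM}(d) and FKG, it exists with probability at least
$\exp(-CTe^{-cn/L})$.

We turn to (i). Consider the Dobrushin measures $\mathbf P$ on $U=U_{-1}$ and
$\mathbf P'$ on $U'=(0,T)\times(-1,2)$, with the bottom side wired and the other sides
free. Then $\mathbf P'=\mathbf P[\,\cdot\,|\calK]$. Run the interface $\gamma$ from the
bottom-left corner, and stop it when it reaches abscissa $T-1$. Let $\eta=1/T$, and let
$X=([0,1]\cup[T-1,T])\times[-1,\frac32]$. For $j\in\{\pm\eta,1\pm\eta\}$, let $\calT_j$ be the
event that $\gamma$ stays in the union of $X$ and of the strip
$\R\times(j-\eta,j+\eta)$. By RSW, its probability is bounded from below uniformly in
$n$. On $\calT_j$, we claim that
\begin{equation}\label{eq:sandwich}
 k(j-\eta)\ \lesssim\ \mathbf P[\calK\,|\,\gamma]
 =\mathbf P[\calK]\,\frac{\mathbf P'[\gamma]}{\mathbf P[\gamma]}\ \lesssim\ k(j+\eta),
\end{equation}
with constants independent of $T$. Indeed, the conditional measure dominates the free
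measure on $U_{j+\eta}\setminus X$. Outside $X$, the side of $\gamma$ that faces $U_2$ is
free. The conditional measure above $\gamma$ is thus dominated by the measure on
$U_{j-\eta}\setminus X$ that is wired along $X$ and free elsewhere. In both rectangles,
dual paths between free sides shield $U_2$ from $X$, so Lemma~\ref{lem:shield} gives
\eqref{eq:sandwich}.

By Theorem~\ref{thm:CI}, $\mathbf P'[\calT_j]/\mathbf P[\calT_j]$ converges to the same
ratio for $\mathrm{SLE}_\kappa$. If needed, we slightly perturb the numerical values
defining $\calT_j$ to make it a continuity set. On $\calT_j$, the density of the stopped
$\mathrm{SLE}_\kappa$ in $U'$ with respect to the one in $U$ is \cite{LSW03,Law09}
\[
 (H_\gamma/H_\emptyset)^{(6-\kappa)/(2\kappa)}\exp\big(\tfrac\cc2\,m(\gamma)\big).
\]
Here $H_\gamma$ is the probability that a Brownian excursion in $U\setminus\gamma$, from the
tip to the target, avoids $U_2$. The quantity $m(\gamma)$ is the Brownian loop measure
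of the loops in $U$ that meet both $\gamma$ and $U_2$. Since $\gamma$ stops near its
target, $H_\gamma\asymp1$. Let $\mathfrak m(j)$ be the mass per unit length of the loops in
$\R\times(-1,3)$ that reach the heights $j$ and $2$. The loops that meet both $X$ and
$U_2$ have bounded mass, and so do those that are affected by the ends of the
rectangle. As $\mathfrak m$ is Lipschitz and $\eta T=1$, we get
$m(\gamma)=T\mathfrak m(j)+O(1)$.

Divide \eqref{eq:sandwich} for $j=1+\eta$ by the same relation for $j=-\eta$, and do
likewise for $j=1-\eta$ and $j=\eta$. The factors $\mathbf P[\calK]$ and $H_\emptyset$ cancel.
For $n$ large, we obtain
\[
 \calD_n(T,0)=\tfrac\cc2\,T\,\big(\mathfrak m(1)-\mathfrak m(0)\big)+O(1).
\]
The difference $\mathfrak m(1)-\mathfrak m(0)$ counts the loops in $\R\times(0,3)$ that reach
the heights $1$ and $2$. The mass per unit length of the loops of duration in $ds$ in a
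strip of width $w$ is, by Poisson summation,
\[
 \frac{ds}{s\sqrt{2\pi s}}\sum_{k\ge1}e^{-\pi^2k^2s/(2w^2)}
 =\Big(\frac w{2\pi s^2}-\frac1{2s\sqrt{2\pi s}}+\frac w{\pi s^2}\sum_{k\ge1}e^{-2k^2w^2/s}\Big)ds .
\]
The first two terms are affine in $w$, and the last one integrates to $\pi/(12w)$. By
inclusion--exclusion,
$\mathfrak m(1)-\mathfrak m(0)=\frac\pi{12}(\frac13+1-\frac12-\frac12)=\frac\pi{36}$.
\end{proof}

\section{Expansions in the massive regime}\label{sec:gradient}

\subsection{Locality}

\begin{lemma}\label{lem:local}
Fix $K$. Suppose that $1/K\le g\le K$ on $D\cap B(z,2R)$, and that $|h|\le K\ind_{B(z,K)}$.
\begin{itemize}
\item[(i)] Changing $D$ and $g$ outside $B(z,R)$ changes $\langle h\rangle_{D,g}$ by
$O(e^{-cR})$.
\item[(ii)] Let $v$ be supported in $B(z,R)$, with $|v|\le1$. Then
\[
 \langle h\rangle_{D,g+v}=\langle h\rangle_{D,g}+\langle h;v\rangle_{D,g}+O(R^4\|v\|_\infty^2).
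\]
Here $\langle h;v\rangle_{D,g}=O(R^2\|h\|_\infty\|v\|_\infty)$ is the limit of the covariance
of $N(h)$ and $N(v)$.
\end{itemize}
The same bounds hold on the lattice, uniformly in $\delta$.
\end{lemma}

\begin{proof}
For (i), couple the measures on $D\cap B(z,R)$ that are free and wired along
$\partial B(z,R)$, by exploring the cluster of this circle in the larger configuration.
They agree on $B(z,K)$ unless the cluster reaches this ball. This has probability
$O(e^{-cR})$ by Theorem~\ref{thm:DM}(d). We conclude by monotonicity, the
Cauchy--Schwarz inequality and Lemma~\ref{lem:moment}. For (ii), the second derivative
of $s\mapsto\phi^0_{D,g+sv}[N(h)]$ is the joint cumulant of $N(h)$, $N(v)$ and $N(v)$. Split
$v$ into $O(R^2)$ pieces supported in unit balls, and use Lemma~\ref{lem:moment}.
\end{proof}

When $g$ is bounded above and below, the lemma allows us to define $\langle h\rangle$ and
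$\langle h;v\rangle$ in the plane $\C$ and in the upper half-plane $\HH$. They are the
limits of their lattice counterparts. For a constant profile $\lambda>0$, invariance
under translations and dilations gives
\[
 \langle h\rangle_{\C,\lambda}=\calE(\lambda)\int h,\qquad \calE(\lambda)=\calE(1)\,\lambda^{2\nu-1}.
\]

Let $e_1$ and $e_2$ be a horizontal and a vertical edge. Let $\Gamma_\delta$ be the measure
that puts, for each $i\in\{1,2\}$ and each edge $f$, a mass
$a_\delta^2\delta^{-2}\Cov_{-a_\delta}(\omega_{e_i},\omega_f)$ at $x_f-x_{e_i}$. By
Theorem~\ref{thm:DM}(d) and \eqref{eq:potter}, the mass at $z$ is
$O(\delta^2(|z|\vee\delta)^{-2\iota'}e^{-c|z|})$. Every subsequential limit $\Gamma$ therefore has
a density and exponential tails. For continuous $h$ and $v$, it satisfies
\begin{equation}\label{eq:Gamma}
 \langle h;v\rangle_{\C,1}=\int h(x)\int v(x+z)\,\Gamma(dz)\,dx .
\end{equation}
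This identity determines $\Gamma$, so $\Gamma_\delta$ converges to $\Gamma$, together with its
moments. The measure $\Gamma$ is symmetric. Taking $v$ constant on a large ball in
Lemma~\ref{lem:local} shows that $\Gamma(\R^2)=\calE'(1)$. Our goal is to compute
\begin{equation}\label{eq:M}
 M=\int|z|^2\,\Gamma(dz)
 =\lim_{t\uparrow0}\,2t^2\sum_f|x_f-x_e|^2\Cov_t(\omega_e,\omega_f),
\end{equation}
where the last sum is written on $\Z^2$.

\subsection{Slowly varying profiles}

Fix smooth functions $G>0$ and $\chi$, with $\chi$ compactly supported. Put
$g=G(\eps\,\cdot)$ and $h=\chi(\eps\,\cdot)$. Let $D$ be a disc centred at the origin such
that $\eps D$ contains a fixed neighbourhood of the support of $\chi$. Errors below are
uniform in $D$. We write $l=\log^2(1/\eps)$, so that $e^{-cl}$ is smaller than any power
of $\eps$.

\begin{proposition}[Bulk]\label{prop:bulk}
As $\eps\to0$,
\[
 \langle h\rangle_{D,g}=\frac1{\eps^2}\int\chi\,\calE(G)+\frac M4\int\frac\chi G\,\nabla^2\log G+o(1).
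\]
\end{proposition}

\begin{proof}
Let $\varrho$ be a smooth function of integral $1$ supported in the unit disc. Write
$h=\int h_z\,dz$, where $h_z=h\varrho(\cdot-z)$. Fix $z$. On $B=B(z,l)$, Taylor's formula gives
\[
 \log g(x)=\log g(z)+y\,\mathrm{Re}\,P(x-z)+\beta|x-z|^2+O(\eps^3l^3),\qquad
 \beta=\tfrac14\nabla^2\log g(z).
\]
Here $\beta=O(\eps^2)$, and $P$ is a complex quadratic polynomial that is $O(\eps l)$ on
$B-z$. We remove the harmonic part by a conformal map. Define $\Phi$ by $\Phi(z)=0$ and
$\Phi'(x)=g(z)^\nu e^{P(x-z)}$. It is injective on $B$, since $\mathrm{Re}\,\Phi'>0$. The
transport of $g$ is
\[
 \tilde g(w)=1+\tilde\beta|w|^2+O(\eps^3l^3),\qquad\tilde\beta=\beta g(z)^{-2\nu}.
\]

By Lemma~\ref{lem:local}(i), we may replace $D$ by $B$. We then apply $\Phi$, and use
the lemma again to replace $(\Phi(B),\tilde g)$ by $(\C,1+v)$. Here $v$ is $\tilde g-1$
multiplied by a continuous cutoff, so that $\|v\|_\infty=O(\eps^2l^2)$.
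Lemma~\ref{lem:local}(ii) and \eqref{eq:Gamma} give
\begin{align*}
 \langle h_z\rangle_{D,g}
 &=\int\tilde h_z\,\big(\calE(1)+\calE'(1)v+\tilde\beta M\big)+O(\eps^3l^C)\\
 &=\int\tilde h_z\,\calE(\tilde g)+\tilde\beta M\int\tilde h_z+O(\eps^3l^C).
\end{align*}
In the first line, we used that $\int|w+\zeta|^2\,\Gamma(d\zeta)=\calE'(1)|w|^2+M$. Since
$y\nu=1$, a change of variables gives $\int\tilde h_z\calE(\tilde g)=\int h_z\calE(g)$. Also,
$\int\tilde h_z=h(z)g(z)^{2\nu-1}+O(\eps)$. The second term is thus
$\beta Mh(z)/g(z)+O(\eps^3)$. It remains to integrate over $z$, which ranges over a set
of area $O(\eps^{-2})$.
\end{proof}

By Lemma~\ref{lem:local}(i), the boundary of $\HH$ adds to the energy a finite amount
$\mathcal S(\lambda)$ per unit length. More precisely, for $\varrho_1$ a smooth even
function of integral $1$ supported in $[-1,1]$,
\[
 \langle\varrho_1\otimes\ind_{(0,R)}\rangle_{\HH,\lambda}=R\,\calE(\lambda)+\mathcal S(\lambda)+O(e^{-cR}).
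\]

\begin{proposition}[Boundary]\label{prop:boundary}
Suppose that $G$ and $\chi$ are even in the second coordinate. As $\eps\to0$,
\[
 \langle h\rangle_{D\cap\HH,g}=\frac12\langle h\rangle_{D,g}
 +\frac1\eps\int_\R\chi(s,0)\,\mathcal S(G(s,0))\,ds+o(1).
\]
\end{proposition}

\begin{proof}
By symmetry, $\frac12\langle h\rangle_{D,g}=\langle h\ind_\HH\rangle_{D,g}$. By
Lemma~\ref{lem:local}(i), the part of $h$ at height more than $l$ contributes $o(1)$ to
$\langle h\ind_\HH\rangle_{D\cap\HH,g}-\langle h\ind_\HH\rangle_{D,g}$. Write the remaining part as
$\int h_s\,ds$, where $h_s(x)=h(x)\varrho_1(x_1-s)\ind_{0<x_2<l}$. For each $s$, replace
$D\cap\HH$ and $D$ by $\HH$ and $\C$, and replace $g$ by the constant $g(s,0)$ outside the
ball of radius $3l$ around $(s,0)$. In this ball, evenness gives
\[
 g=g(s,0)+\partial_1g(s,0)(x_1-s)+O(\eps^2l^2),
\]
and the same holds for $h$. Expand using Lemma~\ref{lem:local}(ii). The terms of order
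$\eps$ are odd under the reflection in the line $x_1=s$, so they vanish. The contribution
of $h_s$ to the difference is therefore $h(s,0)\mathcal S(g(s,0))+O(\eps^2l^C)$. Finally,
$s$ ranges over an interval of length $O(1/\eps)$.
\end{proof}

\section{Derivation of the sum rule}\label{sec:proof}

\subsection{The free energy of a strip}

By Lemma~\ref{lem:local}(i) and translation invariance, the limit
$J(w)=\lim_{T\to\infty}T^{-1}\langle1\rangle_{(0,T)\times(0,w),1}$ exists for every $w>0$.
Moreover, $J(w)=w\calE(1)+2\mathcal S(1)+O(e^{-cw})$ as $w\to\infty$. Write $W$ as the
integral of its derivative with respect to the profile, and rescale. Dominated
convergence, justified by Lemma~\ref{lem:moment}, gives
\[
 \Psi(w):=\lim_{T\to\infty}\frac1T\,W_{(0,T)\times(0,1)}(w^y)=y\int_0^wJ .
\]
Hence there are constants $A$, $B$ and $\gamma_0$ such that
\begin{equation}\label{eq:Psi}
 \Psi(w)=Aw^2+Bw+\gamma_0+o(1)\qquad\text{as }w\to\infty .
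\end{equation}

Let $W_k=W_{(0,T)\times(0,k)}(w^y)$. By scaling, $W_k/T\to\Psi(kw)/k$. With $\delta=1/n$,
we have
\[
 W_1+W_3-2W_2=\lim_{n\to\infty}\big(\calD_n(T,-a_\delta w^y)-\calD_n(T,0)\big),
\]
since the number of edges is affine in $k$. The correlation length at $t=-a_\delta w^y$
is of order $n/w$. Dividing by $T$ and using Proposition~\ref{prop:casimir}, we get
\[
 \Psi(w)+\tfrac13\Psi(3w)-\Psi(2w)=-\frac{\pi\cc}{72}+O(e^{-cw}).
\]
By \eqref{eq:Psi}, the left-hand side tends to $\gamma_0/3$. Thus $\gamma_0=-\pi\cc/24$. In
the strip of width $\pi$ with profile $\lambda=\eps^{-y}$, this gives
\begin{equation}\label{eq:strip}
 \lim_{T\to\infty}\frac1T\,W_{(0,T)\times(0,\pi)}(\lambda)=\frac{\Psi(\pi/\eps)}\pi
 =\frac{\pi A}{\eps^2}+\frac B\eps-\frac{\cc}{24}+o(1).
\end{equation}

\subsection{The same free energy in the half-plane: proof of Theorem~\ref{thm:main}}

Fix a smooth positive radial function $G$ such that $G(x)=|x|^{-y}$ for $|x|\ge1$. The
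function $\chi=yG+x\cdot\nabla G$ is supported in the closed unit disc. Let
$B_T=\{x\in\HH:|x|<e^T\}$ and $A_T=\{x\in B_T:|x|>1\}$. The exponential map sends
$(0,T)\times(0,\pi)$ to $A_T$, and transports $\lambda$ to $\lambda G$. By
Theorem~\ref{thm:field},
\[
 W_{(0,T)\times(0,\pi)}(\lambda)=W_{A_T}(\lambda G).
\]
Let $V(T)=W_{B_T}(\lambda G)$. For fixed $\lambda$, the difference $V(T)-W_{A_T}(\lambda G)$ is
bounded uniformly in $T\ge2$. Indeed, setting the profile to $0$ on $\{|x|<2\}$ changes
each term by $O(1)$, by Lemma~\ref{lem:moment}. The critical measures on $A_T$ and $B_T$
have bounded mutual densities on $\{|x|\ge2\}$, by Lemma~\ref{lem:shield} applied to dual
half-circuits. Thus $V(T)/T$ converges to the left-hand side of \eqref{eq:strip}.

By scaling, $V(T)=W_{B_0}(\lambda e^{yT}G(e^T\cdot))$. The derivative in $T$ of this profile
is $\lambda e^{yT}\chi(e^T\cdot)$. Scaling back,
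\[
 V'(T)=\langle\lambda\chi\rangle_{B_T,\lambda G}
 =\langle\chi(\eps\,\cdot)\rangle_{\eps^{-1}B_T,\,G(\eps\,\cdot)} .
\]
Propositions~\ref{prop:bulk} and~\ref{prop:boundary} provide constants $A'$ and $B'$
such that, uniformly in $T\ge2$,
\[
 V'(T)=\frac{A'}{\eps^2}+\frac{B'}\eps+\frac M8\int_{\R^2}\frac\chi G\,\nabla^2\log G+o(1).
\]
Put $k(r)=r\,\partial_r\log G$, which goes from $k(0)=0$ to $k(1)=-y$. Then $\chi/G=y+k$ and
$\nabla^2\log G=k'/r$, so the integral equals
\[
 2\pi\int_0^1(y+k)\,k'\,dr=-\pi y^2 .
\]
Average over $T$ and compare with \eqref{eq:strip}. The two expansions in $\eps$ describe
the same function, so their constant terms agree:
\[
 -\frac{\pi y^2M}8=-\frac\cc{24},\qquad\text{that is,}\qquad M=\frac{\cc\,\nu^2}{3\pi}.
\]
By \eqref{eq:M}, this proves \eqref{eq:main} for $p\uparrow p_c$. Duality changes the sign
of $t$ and preserves the covariances and the midpoints of the edges, which gives the
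case $p\downarrow p_c$. Finally, the convergence of $\Gamma_\delta$ yields
$\mathsf C(s)=3\pi\nu^{-2}\int_{|z|>s}|z|^2\,\Gamma(dz)$. This function is continuous, because
$\Gamma$ has a density, and it decreases from $\cc$ to $0$.\hfill$\square$

\subsection{The Liouville action: proof of Theorem~\ref{thm:liouville}}

Let $G$ be as in the theorem, and interpolate along the profiles $g_s=G(\eps\,\cdot)^s$
for $s\in[0,1]$. The derivative in $s$ of the expression in the theorem is
\[
 \phi_{\C,g_s}[N(h_s)]-a_\delta\sum_eh_s(x_e)\,\phi_{-a_\delta g_s(x_e)}[E_e],
 \qquad h_s=\partial_sg_s .
\]
It is bounded by Lemma~\ref{lem:moment}, and it converges to
$\langle h_s\rangle_{\C,g_s}-\int h_s\calE(g_s)$ as $\delta\to0$. By
Proposition~\ref{prop:bulk}, this tends as $\eps\to0$, uniformly in $s$, to
\[
 \frac M4\int\log G\cdot s\,\nabla^2\log G=-\frac{sM}4\int|\nabla\log G|^2 .
\]
Integrating over $s$ gives $-\frac M8\int|\nabla\log G|^2$, and
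$M/8=\cc\nu^2/(24\pi)$.\hfill$\square$

\end{document}
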